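\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{propC}{Proposition C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{condition*}{Condition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
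\title[Rational sponges with overlaps]{On the dimension of rational self-affine sponges with arbitrary overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider diagonal affine iterated function systems on $\R^d$ with rational coefficients. Under an explicit condition on the contraction ratios, which holds on a dense set of parameters and does not restrict the overlaps, we prove that the box dimension of the attractor exists, and we compute its Hausdorff and box dimensions. We also show that on the line the cylinders of such a system are spread out as well as their number permits, at every scale below their size. The proofs combine an entropy comparison theorem with the subspace theorem.
\end{abstract}

\maketitle

\section{Introduction and Statements}

The dimension of a diagonal self-affine set, or sponge, is now known when its coordinate systems have no exact overlaps. Falconer~\cite{F} introduced the affinity dimension and showed that it is the typical value. B\'ar\'any, Rams and Simon~\cite{BRS} used Hochman's theorem~\cite{H} to verify this value for explicit planar systems. Following the solution of the exact overlaps conjecture by OpenAI~\cite{OA} and by Kittle and Kogler~\cite{KK}, Rapaport~\cite{R} proved that the Hausdorff dimension takes the expected value whenever no coordinate system has exact overlaps and no two coordinates have the same contraction ratios in modulus.

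Much less is known when exact overlaps are present. The carpets of Bedford~\cite{Be}, McMullen~\cite{Mc}, Lalley and Gatzouras~\cite{LG} and Bara\'nski~\cite{Bar} are of this kind, and Fraser and Shmerkin~\cite{FS} treated carpets with overlapping columns. In higher dimensions, Kenyon and Peres~\cite{KP} studied sets invariant under diagonal toral endomorphisms. For more general sponges, Das and Simmons~\cite{DS} computed the Hausdorff dimension using non-stationary Bernoulli measures (see also \cite{BB}), and Kolossv\'ary~\cite{Ko} computed the box dimension. These two results assume that the relevant projections of the cylinders either coincide or do not overlap.

Without such an assumption there is a new difficulty. In one coordinate the cylinders may be far more numerous than their size allows. The dimension of the sponge can then depend on their distribution at scales exponentially smaller than their size, which is a Diophantine question. Banaji~\cite{Ban} recently exploited this, with a Liouville translation, to construct a sponge in $\R^3$ whose box dimension does not exist.

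Our aim is to answer this question for a dense class of rational systems, and thereby to determine their dimensions with no assumption on the overlaps.

Let
\begin{equation}\label{eIFS}
\Phi=\left\{S_i(x)=A_ix+t_i\right\}_{i=1}^m,\qquad A_i=\mathrm{diag}(r_{i,1},\dots,r_{i,d}),\quad 0<|r_{i,k}|<1,
\end{equation}
be an iterated function system (IFS) on $\R^d$ with attractor $\Lambda$. For a finite word $\ii$, let $S_{\ii}$ be the corresponding composition, $S_{\ii,k}$ its action on the $k$th coordinate, and $r_{\ii,k}$ the ratio of $S_{\ii,k}$. We write $[d]=\{1,\dots,d\}$. Logarithms are to base~$2$.

\begin{condition*}
We say that $\Phi$ is a \underline{rational system in general position} if all $A_i$ and $t_i$ have rational entries and the following hold for every $k\in[d]$.
\begin{enumerate}
\item The numerators of $r_{1,k},\dots,r_{m,k}$ are coprime to all of their denominators.
\item The vector $(\log|r_{i,k}|)_{i=1}^m$ is not proportional to an integer vector.
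\item It is not proportional to $(\log|r_{i,l}|)_{i=1}^m$ for any $l\ne k$.
\end{enumerate}
\end{condition*}

Part (1) is automatic for dyadic ratios, and a small dyadic perturbation achieves (2) and (3). So for $m\geq2$ these systems are dense. The translations are arbitrary rational vectors.

Let $\mathcal P_N$ be the set of probability vectors on $[m]^N$. For a random word $\omega$ with law $P\in\mathcal P_N$ and for $J\subseteq[d]$, put
\[
h_J(P)=\tfrac1N H\big((S_{\omega,k})_{k\in J}\big),\qquad \chi_k(P)=-\tfrac1N\,\E\log|r_{\omega,k}|,
\]
where $H$ is Shannon entropy. A \emph{strategy} is a measurable map $\pp\colon[0,\infty)\to\mathcal P_N$. For $T>0$ define
\begin{equation}\label{ecut}
F_{\pp}(T)=\min_{\tau_1,\dots,\tau_d\geq0}\left\{\int_0^\infty h_{\{k:\,u<\tau_k\}}(\pp(u))\,du+\sum_{k=1}^d\Big(T-\int_0^{\tau_k}\chi_k(\pp(u))\,du\Big)^+\right\}.
\end{equation}
The expression in braces is the cost of a cover at scale $2^{-T}$. We specify the $k$th coordinate of the cylinder up to time $\tau_k$, and then cover the whole of the remaining interval. Taking suprema over strategies with values in $\mathcal P_N$, let
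\[
d_N^B=\sup_{\pp}F_{\pp}(1),\qquad d_N^H=\sup_{\pp}\liminf_{T\to\infty}\frac{F_{\pp}(T)}{T}.
\]

\begin{theoremA}
Let $\Phi$ be a rational system in general position. Then the box dimension of $\Lambda$ exists, and
\[
\dim_B\Lambda=\lim_{N\to\infty}d_N^B,\qquad \dim_H\Lambda=\lim_{N\to\infty}d_N^H.
\]
More precisely, both $d_N^B-\dim_B\Lambda$ and $d_N^H-\dim_H\Lambda$ lie in $[0,C\log N/N]$ for all $N\geq2$, where $C$ depends only on $\Phi$.
\end{theoremA}

The Diophantine content of Theorem~A is easiest to see on the line. Let $N_\delta(X)$ be the least number of cubes of side $\delta$ needed to cover $X$.

\begin{theoremB}
Let $d=1$, let $\Phi$ be a rational system in general position, and let $X_n=\{S_{\ii}(0):|r_{\ii}|\geq2^{-n}\}$. Then, uniformly in $0<\delta\leq2^{-n}$,
\[
N_\delta(X_n)=2^{o(n)}\min\{\delta^{-1},\sharp X_n\}.
\]
\end{theoremB}

For example, take $\Phi=\{5x/8,\,(7x+1)/8\}$, which has no exact overlaps and has similarity dimension $s\approx2.6$. Then $X_n$ contains $2^{sn-o(n)}$ points that are $2^{-sn}$-separated, which is best possible. Hochman's theorem gives the statement of Theorem~B at $\delta=2^{-n}$, where for this example it says only that the attractor has dimension one. Spacings at finer scales were studied for typical Bernoulli convolutions by Benjamini and Solomyak~\cite{BS}.

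The upper bounds in Theorem~A hold for all real parameters.

\begin{propC}
For every IFS of the form \eqref{eIFS} and every $N\geq1$, we have $\overline{\dim}_B\Lambda\leq d_N^B$ and $\dim_H\Lambda\leq d_N^H$.
\end{propC}

\begin{remark}
Suppose that the coordinate systems have no exact overlaps once identical maps are identified. The maps may still share rows and columns, and these may overlap in any other way. Then $h_J(P^{\otimes N})=h_J(P)$ for $P\in\mathcal P_1$, so $d_N^B\geq d_1^B$ and $d_N^H\geq d_1^H$. In this case Theorem~A and Proposition~C give $\dim_B\Lambda=d_1^B$ and $\dim_H\Lambda=d_1^H$.
\end{remark}

The lower bounds rest on a comparison theorem. It says that the digits of the system can be replaced by a complete set of digits which is present with a suitable probability.

Assume, after conjugating by a dilation, that $t_i\in\Z^d$. The \emph{type} of a word is the vector $\alpha$ of its letter counts. For $\alpha\in\Z^m$ put $A_\alpha=\prod_iA_i^{\alpha_i}$, and let $r_{\alpha,k}$ be its $k$th entry. For $\alpha\geq0$ let $b_k(\alpha)$ be the denominator of $r_{\alpha,k}$. Let $U_\alpha^J$ be the random vector whose $k$th coordinate is uniform on $b_k(\alpha)^{-1}\Z\cap[0,1)$ for $k\in J$, independently, and is zero for $k\notin J$.

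A \emph{block} is a random word $\omega$ of non-random type. Write $Z=S_\omega(0)$, and let $Z^J$ be the vector of its coordinates in $J$. A vector $\rho\in[0,\infty)^d$ is \emph{admissible} for $\omega$ if
\[
\sum_{k\in J}\rho_k\leq H(Z^J\bmod1)\qquad\text{for all }J\subseteq[d].
\]
Put $\one=(1,\dots,1)\in\Z^m$.

\begin{theoremD}
Let $\Phi$ be a rational system in general position with $t_i\in\Z^d$. For every $\eps>0$ and $N\geq1$ there are $n,L\geq1$, with $mL\leq\eps nN$, such that the following holds. For every block $\omega$ of length $N$ and type $\alpha$ there is a block $\omega^*$ of type $\alpha^*=n\alpha+L\one$ such that
\[
H\big(W+S_{\omega^*}(0)\big)\geq\int_0^1H\big(W+U_{\alpha^*}^{\{k:\,f_k>\lambda\}}\big)\,d\lambda-\eps nN,\qquad f_k=\frac{n\rho_k}{\log b_k(\alpha^*)},
\]
for every $\rho$ admissible for $\omega$ and every independent, finitely supported random vector $W\in\Q^d$.
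\end{theoremD}

Since $W$ is arbitrary, the blocks of a long word can be replaced one at a time, as in Lindeberg's proof of the central limit theorem. This reduces the problem to a sum of boundedly many arithmetic progressions, to which the subspace theorem applies. The proof of Theorem~D is an induction on the length of the blocks. One of its steps adapts the local entropy averages of Hochman and Shmerkin~\cite{HS}.

\begin{remark}
By Proposition~C, the lower box dimension in Banaji's example is smaller than $\inf_Nd_N^B$, so Theorem~A needs some hypothesis. We do not claim that ours is optimal. In particular, our method does not treat homogeneous systems, and we do not know whether Theorem~B holds for $\{2x/3,\,2x/3+1\}$.
\end{remark}

\section{Preliminaries}

Implicit constants depend only on $\Phi$ unless stated otherwise. Let $\cD_T$ be the partition into dyadic cubes of side $2^{-\lfloor T\rfloor}$, and let $H(X,\cD_T)$ be the entropy of $X$ with respect to it. Fix $C_0$ with $C_0\log(1/|r_{i,k}|)\geq2$ for all $i,k$. The minimum in \eqref{ecut} is attained with all $\tau_k\leq C_0T$. Until Section~\ref{sC}, $\Phi$ is a rational system in general position with $t_i\in\Z^d$.

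Let $g$ be a submodular function on the subsets of a finite set $E$, and write $g(\cB\mid\mathcal C)=g(\cB\cup\mathcal C)-g(\mathcal C)$. Suppose that $g(\emptyset)=0$ and that $E$ is ordered. The \emph{greedy measure} $x(e)=g(e\mid\{e':e'\prec e\})$ satisfies
\begin{equation}\label{egreedy}
g(\cB\mid\cB^c)\leq x(\cB)\leq g(\cB),
\end{equation}
with equality on the right for initial segments. We use the following three results.

\begin{theorem}[Lov\'asz \cite{Lo}]\label{tLo}
Let $g$ be submodular and let $\cR\subseteq E$ be a random set with $\PP(e\in\cR)=f_e$. Then $\E g(\cR)\geq\int_0^1g(\{e:f_e>\lambda\})\,d\lambda$.
\end{theorem}

\begin{theorem}[Edmonds \cite{Ed}]\label{tEd}
Let $g_1,g_2$ be increasing submodular functions vanishing on $\emptyset$. There is a measure $\rho\geq0$ on $E$ such that $\rho(\cB)\leq\min\{g_1(\cB),g_2(\cB)\}$ for all $\cB$, and $\rho(E)=\min_{\cB}\{g_1(\cB^c)+g_2(\cB)\}$.
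\end{theorem}

\begin{theorem}[Evertse {\cite[Theorem~2]{Ev}}]\label{tEv}
Let $\mathcal S$ be a finite set of primes, $K\geq1$ and $\delta>0$. There is $c>0$ such that, for all integers $x_1,\dots,x_K$ no non-empty subsum of which vanishes,
\[
|x_1+\dots+x_K|\prod_{j=1}^K\Big(|x_j|\prod_{p\in\mathcal S}|x_j|_p\Big)\geq c\max_j|x_j|^{1-\delta}.
\]
\end{theorem}

For independent, finitely supported random vectors write
\[
I_W(X)=H(W+X)-H(W)\in[0,H(X)].
\]
The Kaimanovich--Vershik inequality~\cite{KV} states that $I_{W+Y}(X)\leq I_W(X)$. Hence $\cB\mapsto I_W(\sum_{e\in\cB}X_e)$ is increasing and submodular when the $X_e$ are independent. It also gives
\begin{equation}\label{eabs}
0\leq I_W(X+U)-I_W(U)\leq H(X+U)-H(U).
\end{equation}
In particular, if $X$ and $U$ take values in a set $G$, then
\begin{equation}\label{esame}
|I_W(X)-I_W(U)|\leq\log\sharp(G+G)-\min\{H(X),H(U)\}.
\end{equation}

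By part (1) of the Condition, $b_k(\alpha+\alpha')=b_k(\alpha)b_k(\alpha')$ for $\alpha,\alpha'\geq0$. Put $\Gamma_\alpha=\prod_kb_k(\alpha)^{-1}\Z$. For a word $\ii$ of type $\alpha$ we have $S_{\ii}(0)\in\Gamma_\alpha$ and $\|S_{\ii}(0)\|_\infty\leq C_1$, for a constant $C_1\geq1$.

\begin{lemma}\label{ldecode}
Let $X\in\Gamma_\alpha$ and $X'\in\Gamma_{\alpha'}$. Then $(X+A_\alpha X')^J\bmod1$ determines $(X')^J\bmod1$. If $X$ and $X'$ are independent, then
\[
H\big((X+A_\alpha X')^J\bmod1\big)\geq H(X^J\bmod1)+H\big((X')^J\bmod1\big).
\]
\end{lemma}

\begin{proof}
Multiplying the $k$th coordinate by $b_k(\alpha)$ gives $aX'_k\bmod1$, where $a$ is the numerator of $r_{\alpha,k}$. This integer is invertible modulo $b_k(\alpha')$, which proves the first claim. Given $X'$, the sum is a translate of $X$, and the inequality follows.
\end{proof}

Applying this repeatedly, starting from the last term, we see that a sum
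\begin{equation}\label{edigits}
\textstyle\sum_jA_{\alpha_1+\dots+\alpha_{j-1}}u_j,\qquad u_j\in\Gamma_{\alpha_j}\cap[0,1)^d,
\end{equation}
determines all the $u_j$. Such sums have norm $O(1)$.

\section{Proof of Theorem A}\label{sA}

We assume Proposition~C and Theorem~D for now. The main estimate is the following.

\begin{proposition}\label{pent}
Let $N\geq2$, $0<\eps<1/2$ and $\eps'=\eps+(\log N)/N$. There are $M$ and $T_0$ with the following property. For every strategy $\pp$ with values in $\mathcal P_N$ there is an infinite concatenation of independent blocks of length $M$ whose natural projection $Y\in\Lambda$ satisfies
\[
H(Y,\cD_T)\geq F_{\pp}(T)-O(\eps'T)\qquad\text{for all integers }T\geq T_0.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the blocks.} Let $P\in\mathcal P_N$. Conditioning on the type loses $O(\log N)$ entropy. Once the type is fixed, passing from $(S_{\omega,k})_{k\in J}$ to $Z^J\bmod1$ loses $O(1)$.

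Concatenate $n_0=\lceil(N+1)^m/\eps\rceil$ independent words, each having law $P$ conditioned on a type. Use each type a number of times that is within $1$ of $n_0$ times its probability. Call the resulting block $\omega_P$. Let $\omega_P^*$ be the block given by Theorem~D, and let $M=nn_0N+mL$ be its length. By Lemma~\ref{ldecode},
\begin{equation}\label{eblock}
\begin{gathered}
g_P(J):=nH\big(S_{\omega_P}(0)^J\bmod1\big)\geq M\big(h_J(P)-O(\eps')\big),\\
-\log|r_{\omega_P^*,k}|=M\big(\chi_k(P)+O(\eps)\big).
\end{gathered}
\end{equation}

Put $u_0=0$ and $u_{i+1}=u_i+M\lfloor1+\eps u_i/M\rfloor$. Call $[u_i,u_{i+1})$ the $i$th \emph{stretch}, and let $P_i$ be the average of $\pp$ over it. Fill this stretch with $n_i=(u_{i+1}-u_i)/M$ independent copies of $\omega^*_{P_i}$. This defines the infinite word, and
\[
Y=\sum_jR_jZ_j,
\]
where $Z_j$ is the translation part of the $j$th block and $R_j$ is the non-random linear part of the preceding word. Let $2^{-X_k(u)}$ be the modulus of the $k$th ratio of the first $u$ letters. For multiples $u$ of $M$,
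\begin{equation}\label{eX}
X_k(u)=\int_0^u\chi_k(\pp(v))\,dv+O(\eps u+M).
\end{equation}

\emph{Step 2: choice of the rates.} Let $T$ be large and let $\mathcal I=\{i:\eps T\leq u_i\leq C_0T\}$. There are at most $K=K(\eps)$ such stretches, and each has length between $\eps^2T$ and $O(\eps T)$. For $\cB\subseteq\mathcal I\times[d]$ put
\[
g_1(\cB)=\sum_{i\in\mathcal I}n_i\,g_{P_i}(\{k:(i,k)\in\cB\}),\qquad
g_2(\cB)=\sum_k\max_{i:\,(i,k)\in\cB}\big(T-2\eps T-X_k(u_{i+1})\big)^+,
\]
where an empty maximum is $0$. Both functions are increasing and submodular.

Given $\cB$, let $\tau_k$ be the least $u_i$ with $(i,k)\in\cB$, or the end of the last stretch in $\mathcal I$ if there is none. By \eqref{eblock} and the concavity of $h_J$, the number $g_1(\cB^c)$ is at least the first term of \eqref{ecut}, up to $O(\eps'T)$. By \eqref{eX}, $g_2(\cB)$ is at least the second term, up to $O(\eps T)$. So Theorem~\ref{tEd} gives numbers $\rho_{i,k}\geq0$ such that $(\rho_{i,k}/(nn_i))_k$ is admissible for $\omega_{P_i}$ and
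\begin{equation}\label{eflow}
\sum_{i,k}\rho_{i,k}\geq F_{\pp}(T)-O(\eps'T),\qquad
\sum_{i'\geq i}\rho_{i',k}\leq\big(T-2\eps T-X_k(u_{i+1})\big)^+.
\end{equation}

\emph{Step 3: replacing the blocks.} Let $Y'$ be the sum of the terms $R_jZ_j$ from the stretches in $\mathcal I$. Conditioning on the other terms gives $H(Y,\cD_T)\geq H(Y',\cD_T)-O(1)$.

Let $B$ be a multiple of $2^T$ and of all the denominators of the word up to the end of these stretches. Let $V=(V_1,\dots,V_d)$ be uniform on $B^{-1}\Z^d\cap[0,2^{-T})^d$. Then $H(Y',\cD_T)=I_V(Y')+O(1)$.

Apply Theorem~D to each block $j$ in turn, with $W$ equal to $R_j^{-1}$ times the sum of all the other terms. Each replacement loses at most $\eps M$. At the end the coordinates are independent, given the parameters $\lambda$, so
\begin{equation}\label{ereplace}
I_V(Y')\geq\sum_k\E\varphi_k(\cR_k)-O(\eps T),\qquad \varphi_k(\cR)=I_{V_k}\Big(\sum_{j\in\cR}R_{j,k}U_{j,k}\Big).
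\end{equation}
Here $R_{j,k}$ is the $k$th entry of $R_j$. The variable $U_{j,k}$ is uniform on $b_{j,k}^{-1}\Z\cap[0,1)$, where $b_{j,k}$ is the $k$th denominator of block $j$. The set $\cR_k$ contains each block $j$ of stretch $i$ independently, with probability $f_{i,k}=\rho_{i,k}/(n_i\log b_{j,k})$.

\emph{Step 4: the subspace theorem.} Fix $k$. Split each stretch into $K'$ runs of consecutive blocks, as evenly as possible. For a run $I$ let $b_I=\prod_{j\in I}b_{j,k}$, and let $R_I$ be $R_{j,k}$ for the first block $j$ of $I$.

Select each whole run of stretch $i$ independently with probability $f_{i,k}$, and let $\cR'$ be the union of the selected runs. Theorem~\ref{tLo}, applied to one run at a time, gives $\E\varphi_k(\cR_k)\geq\E\varphi_k(\cR')$. The sum of $\log b_I$ over the selected runs of stretch $i$ has mean $\rho_{i,k}$ and variance $O(T^2/K')$. Choose $K'=K'(\eps)$ so that, with probability at least $1-\eps$, all these sums are within $\eps T/K$ of their means.

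We claim that on this event, distinct choices of the digits $(U_{j,k})_{j\in\cR'}$ give sums more than $2^{-T}$ apart. The difference of two such sums is $\sum_I\xi_I$, taken over the selected runs on which the digits differ, where
\[
\xi_I=R_Ic_I/b_I,\qquad c_I\in\Z,\quad |c_I|=O(b_I).
\]
No subsum vanishes, since \eqref{edigits} determines its digits. We may clear denominators by multiplying by an integer of size $2^{O(T)}$ composed of the primes occurring in the ratios $r_{i,k}$. Then $\xi_I$ becomes $c_I$ times a product of these primes, up to sign.

Let $I_0$ be the first run in the sum, and suppose that it lies in stretch $i$. There are at most $KK'$ terms. By Theorem~\ref{tEv},
\[
\Big|\sum_I\xi_I\Big|\geq c\,2^{-O(\delta T)}\frac{|\xi_{I_0}|}{\prod_I|c_I|}\geq c'\,2^{-O(\delta T)}\frac{|R_{I_0}|}{\prod_Ib_I},
\]
where $c,c'>0$ depend only on $\Phi$, $\eps$ and $\delta$. Since $I_0$ was selected, $\rho_{i,k}>0$. So \eqref{eflow} gives $\sum_I\log b_I\leq T-\eps T-X_k(u_{i+1})$. Also $|R_{I_0}|\geq2^{-X_k(u_{i+1})}$. The claim follows if $\delta$ is a small multiple of $\eps$ and $T\geq T_0$, with $T_0$ independent of $\pp$.

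On the above event the translates of $V_k$ by these sums have disjoint supports, so
\[
\varphi_k(\cR')=\sum_{j\in\cR'}\log b_{j,k}\geq\sum_i\rho_{i,k}-\eps T.
\]
Combining this with \eqref{eflow} and \eqref{ereplace} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~A]
The upper bounds are Proposition~C. For any strategy $\pp$ we have $F_{\pp(\cdot/T)}(T)=TF_{\pp}(1)$. Since $T_0$ does not depend on the strategy, Proposition~\ref{pent} gives $\underline{\dim}_B\Lambda\geq d_N^B-O(\eps')$. Letting $\eps\to0$ and then $N\to\infty$ proves all the claims about the box dimension.

For the Hausdorff dimension, fix $\pp$ and let $\mu$ be the law of $Y$. Let $Y_T$ be the sum of the first $\lceil C_0T/M\rceil$ terms $R_jZ_j$, so that $\|Y-Y_T\|_\infty=O(2^{-2T})$. Let $\mu_T$ be the law of $Y_T$, and put $G=-\log\mu_T(B(Y_T,2^{-T}))$, using closed balls in the maximum norm. Then $\E G\geq H(Y,\cD_T)-O(1)$.

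To bound the variance, define $G_j$ in the same way from $Y_T-R_jZ_j$ and its law $\nu$. It does not depend on $Z_j$. If $\pi_j$ is the mass function of $Z_j$, then $G-G_j\leq-\log\pi_j(Z_j)$, which has second moment $O(M^2)$. In the other direction, for every $a\in\R^d$,
\[
\int\frac{\nu(B(y+a,2^{-T}))}{\nu(B(y,2^{-T}))}\,d\nu(y)\leq\sum_{Q\in\cD_T}\nu(3Q+a)\leq3^d,
\]
where $3Q$ is the union of $Q$ and its neighbours. Averaging over $a=R_j(Z_j-Z_j')$, with $Z_j'$ an independent copy of $Z_j$, gives $\E2^{G_j-G}\leq3^d$. Hence $\E(G-G_j)^2=O(M^2)$, and the Efron--Stein inequality \cite[Theorem~3.1]{BLM} gives $\mathrm{Var}\,G=O(MT)$.

By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely $G=\E G+o(T)$ as $T$ runs through the squares. Moreover, $\mu(B(Y,2^{-T-1}))\leq2^{-G}$ for large $T$. Therefore, almost surely,
\[
\liminf_{r\to0}\frac{\log\mu(B(Y,r))}{\log r}\geq\liminf_{T\to\infty}\frac{F_{\pp}(T)}T-O(\eps').
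\]
The mass distribution principle gives $\dim_H\Lambda\geq d_N^H-O(\eps')$, and we let $\eps\to0$.
\end{proof}

\section{Proof of Theorem B}

The upper bound is clear, since $X_n$ is bounded. Let $s=\limsup\frac1n\log\sharp X_n$, which is finite. We may assume that $s>0$. Let $\eps>0$ be small.

The words defining $X_{n'}$ have only polynomially many types. So for some arbitrarily large $n'$, the words of a single type give at least $2^{(s-\eps)n'}$ distinct points of $X_{n'}$. Let $N$ be their length, and let $P$ be uniform on a set of representatives. Writing $h=h_{\{1\}}(P)$ and $\chi=\chi_1(P)$, we have $h/\chi\geq s-\eps$. We may also assume that $(\log N)/N\leq\eps$.

Put $\tau=(1-C_2\eps)n/\chi$, where $C_2$ is a large constant. Let $\pp$ equal $P$ on $[0,\tau)$ and a fixed point mass afterwards. For $T\geq n$, the expression in \eqref{ecut} is affine in $\tau_1\in[0,\tau]$. It equals $T$ at $\tau_1=0$, and it is at least $h\tau$ for $\tau_1\geq\tau$. Thus
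\[
F_{\pp}(T)\geq\min\{T,h\tau\}\geq\min\{T,sn\}-O(\eps n).
\]

In Step 1 of Section~\ref{sA}, the block attached to a point mass may be taken to be a fixed word of the right type, because only $\rho=0$ is admissible for it. The infinite word is then non-random from the end $u$ of the stretch containing $\tau$. By \eqref{eX}, $X_1(u)\leq n$ if $C_2$ and $n$ are large. So $Y$ takes values in a translate of $X_n$.

Proposition~\ref{pent} now gives
\[
\log N_{2^{-T}}(X_n)\geq\min\{T,sn\}-O(\eps n)
\]
for large $n$ and $n\leq T\leq(s+2)n$. By monotonicity the same holds for all $T\geq n$. Since $\log\sharp X_n\leq sn+o(n)$ and $\eps$ is arbitrary, the theorem follows.\qed

\section{Proof of Theorem D}

We begin with a discrete projection estimate, proved by Kaufman's method~\cite{Ka}.

\begin{lemma}\label{lproj}
Let $\ell\geq2$, $K\geq1$ and $0\leq\sigma\leq1$. Let $X,V,y$ be independent, finitely supported real random variables, with $X$ in an interval of length $O(1)$ and $|V|=O(1)$. Suppose that every interval $I$ of length $r\geq2^{-\ell}$ satisfies $\PP(V\in I)\leq Kr^\sigma$ and $\PP(y\in I)=O(r)$. Then
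\[
H(X+yV,\cD_\ell\mid y)\geq(1-\sigma)H(X,\cD_\ell)+\sigma\ell-O(\log K\ell).
\]
\end{lemma}

\begin{proof}
Condition on the integer part of $-\log\PP(\cD_\ell(X))$, truncated at $\ell$. This takes $O(\ell)$ values. Under each conditional law, every interval of $\cD_\ell$ has mass at most $2^{-h}$, where the average of $h$ is at least $H(X,\cD_\ell)-O(\log\ell)$. Fix one such law.

Let $X',V'$ be independent copies of $X,V$, and put $r=\max\{|V-V'|,2^{-\ell}\}$. Given $V$ and $V'$, the probability that $X+yV$ and $X'+yV'$ lie in the same interval of $\cD_\ell$ is
\[
O\big(\min\{2^{-h},2^{-\ell}/r\}\big)=O\big(2^{-(1-\sigma)h-\sigma\ell}r^{-\sigma}\big).
\]
Also $\E r^{-\sigma}=O(K\ell)$. Entropy is at least minus the logarithm of the collision probability, so Jensen's inequality finishes the proof.
\end{proof}

Now let $\omega$ be a block of type $\alpha$ and length $N$, and let $0<\eta<1/2$. Write $b_k=b_k(\alpha)$ and $\theta_k=-\log|r_{\alpha,k}|$. Both $\theta_k$ and $\log b_k$ are comparable to $N$. Given $L$ and $n$, let $z$ be uniform on $\{0,\dots,L\}^m$, and form the block
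\begin{equation}\label epad
\omega'=1^{z_1}\cdots m^{z_m}\;\omega_0\cdots\omega_{n-1}\;1^{L-z_1}\cdots m^{L-z_m},
\end{equation}
where the $\omega_u$ are independent copies of $\omega$. Its type is $\alpha'=n\alpha+L\one$.

Let $\cN=\{0,\dots,n-1\}$, and fix a finitely supported $W\in\Gamma_{\alpha'}$. For each value of $z$, and for $D\subseteq\cN$ and $\cB\subseteq\cN\times[d]$, put
\[
Z_D=\sum_{u\in D}A_{z+u\alpha}Z_u,\qquad U_{\cB}=\sum_{(u,k)\in\cB}A_{z+u\alpha}U_{u}^{k},\qquad\varphi_z(\cB)=I_W(U_{\cB}).
\]
Here $Z_u=S_{\omega_u}(0)$, and the $U_u^k$ are independent copies of $U_\alpha^{\{k\}}$. We identify $D$ with $D\times[d]$. Define
\[
\kappa_z=\max_{D\subseteq\cN}\big(\varphi_z(D)+\varphi_z(D^c)-\varphi_z(\cN)\big),\qquad
\cL_z(f)=\int_0^1\varphi_z(\cN\times\{k:f_k>\lambda\})\,d\lambda.
\]
The number $\kappa_z$ measures the failure of $\varphi_z$ to be additive over positions. The next two lemmas treat the cases where it is large and small. The first is a sampling argument in the manner of Feige, Mirrokni and Vondr\'ak~\cite{FMV}.

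\begin{lemma}\label{lgain}
Let $f\in[\eta,1-\eta]^d$ and $\cR=\{(u,k):f_k>\lambda_u\}$, where the $\lambda_u$ are independent and uniform on $[0,1]$. Then $\E\varphi_z(\cR)\geq\cL_z(f)+\eta^2\kappa_z/2$ for every $z$.
\end{lemma}

\begin{proof}
Order $\cN\times[d]$ so that $f_k$ is non-increasing, and let $x$ be the greedy measure of $\varphi_z$. Then $\E x(\cR)=\cL_z(f)$. The function $g=\varphi_z-x$ is submodular and non-negative, and $g(\cN)=0$. Hence $g(D)\geq\kappa_z/2$ for some $D\subseteq\cN$. The sets $\cR\cap D$ and $\cR\cap D^c$ are independent. Applying Theorem~\ref{tLo} first on $D^c$ and then on $D$ gives
\[
\E g(\cR)\geq\eta\,\E g(\cR\cap D)\geq\eta^2g(D).\qedhere
\]
\end{proof}

\begin{lemma}\label{lrigid}
Let $N\geq1/\eta$. Let $L$ be large in terms of $N$ and $\eta$, and let $n$ be large in terms of $L$. Suppose that $\E\kappa_z\leq\eta^2nN$. If $\rho$ is admissible for $\omega$ and $f_k=\rho_k/\log b_k$, then
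\[
\E I_W(Z_{\cN})\geq\E\cL_z(f)-O(\eta nN),
\]
where the expectations are over $z$.
\end{lemma}

\begin{proof}
Choose an integer $q=O(1)$ with $2^{-q\theta_k}\leq(8C_1b_k)^{-1}$ for all $k$. Let $w$ be a multiple of $q$ which is large in terms of $N$ and $\eta$, and put $\ell_k=w\theta_k$. We choose $L$ after $w$, and $n$ after $L$.

Let $\mathcal V$ be the set of pairs $(k,v)$ such that $v=\infty$ or $v$ is a prime dividing the numerator of some $r_{i,k}$. Let $e_k\in\R^{\mathcal V}$ be the unit vector of $(k,\infty)$. For $s\in\R^{\mathcal V}$, partition $\Q^d$ according to the intervals $\cD_{s_{k,\infty}}(x_k)$ and the cosets $x_k+p^{\lfloor s_{k,p}/\log p\rfloor}\Z_p$, for $(k,p)\in\mathcal V$. Denote this partition by $\cD_s$ and the entropy of $X$ with respect to it by $H(X;s)$. For $s\leq s'$ write $H(X;s'\mid s)=H(X;s')-H(X;s)$. We use the following elementary facts.
\begin{itemize}
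\item $0\leq H(X;s'\mid s)\leq\|s'-s\|_1+O(1)$.
\item By submodularity of entropy, an increment of $H(X;\cdot)$ in one group of coordinates can only decrease when the other coordinates are increased.
\item Adding an independent summand to $X$ decreases $H(X;s)$, $H(X;s'\mid s)$ and $H(X)-H(X;s)$ by at most $O(1)$.
\item Call $x$ \emph{$s$-small} if $|x_k|=O(2^{-s_{k,\infty}})$ and $|x_k|_p\leq2^{-s_{k,p}}$ for all $k$ and all $(k,p)\in\mathcal V$. If $Y$ is $s$-small, then each of $\cD_s(X)$ and $\cD_s(X+Y)$ determines the other up to $O(1)$ choices.
\end{itemize}
For $\gamma\in\Z^m$ let $s(\gamma)=(-\log|r_{\gamma,k}|_v)_{(k,v)\in\mathcal V}$. This is linear in $\gamma$. By part (1) of the Condition, $s(\gamma)\geq0$ for $\gamma\geq0$, and all coordinates of $s(\one)$ are positive.

In averages below, $\gamma=z+u\alpha$ with $u$ uniform on $\cN$. Translating $\gamma$ by a fixed vector changes its law by $o(1)$ in total variation. Here and below $o(1)$ refers to $L\to\infty$, and is uniform in $n$ and $W$. Put
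\begin{gather*}
\bar H(s)=\E\big[H(W;s(\gamma)+s)-H(W;s(\gamma))\big],\\
\Delta_k(s)=\bar H(s+\ell_ke_k)-\bar H(s),\qquad \beta_k=(1-\Delta_k(0)/\ell_k)^+.
\end{gather*}
We shall compare both sides of the lemma with $n\sum_k\rho_k\beta_k$.

\emph{Step 1: the real place decouples.} We show that for every fixed $s$ with $s_{k,\infty}=0$,
\begin{equation}\label{edec}
\Delta_k(s)=\Delta_k(0)+o(1).
\end{equation}
This is an entropy analogue of the product structure of leafwise measures in \cite{EK}.

For fixed $s$ and $\gamma_0\in\Z^m$ we have
\begin{equation}\label{eper}
\bar H(s+s(\gamma_0))=\bar H(s)+\bar H(s(\gamma_0))+o(1).
\end{equation}
Let $j\in\mathcal V$ be different from $(k,\infty)$. By parts (2) and (3) of the Condition, the linear forms $s_j(\cdot)$ and $s_{k,\infty}(\cdot)$ are not proportional. So there is $\gamma_0$ such that $a=s(\gamma_0)$ has $a_{k,\infty}\geq\ell_k$ and $a_j<0$. Let $\mathcal V^-$ be the set of coordinates where $a$ is negative, and let $a^+$ be the positive part of $a$. By \eqref{eper},
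\[
\Delta_k(s)+\big[\bar H(s+a^+)-\bar H(s+\ell_ke_k)\big]-\big[\bar H(s+a^+)-\bar H(s+a)\big]=\bar H(a)+o(1).
\]
The first two terms are increments outside $\mathcal V^-$, and the last bracket is an increment in $\mathcal V^-$.

For a positive integer $c$ write $s(c\one)=v'+v''$, with $v'$ supported on $\mathcal V^-$ and $v''$ on its complement. Replace $s$ by $s+v'$. The first two terms do not increase. By \eqref{eper}, the effect on the last bracket is the same, up to $o(1)$, as that of replacing $s$ by $s-v''$. So this bracket does not decrease, up to $o(1)$. As the right-hand side does not depend on $s$, we get $\Delta_k(s+v')=\Delta_k(s)+o(1)$.

Since $v'_j$ can be arbitrarily large, monotonicity shows that any fixed change of $s_j$ changes $\Delta_k(s)$ by $o(1)$. This proves \eqref{edec}.

\emph{Step 2: a lower bound for the digits of the system.} We show that
\begin{equation}\label{elow}
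\E I_W(Z_{\cN})\geq n\sum_k\rho_k\beta_k-O(\eta nN).
\end{equation}
Relabel the coordinates so that $\beta_1\geq\dots\geq\beta_d$, and put $H_k=H(Z^{\{k\}}\mid Z^{[k-1]})$. By admissibility and summation by parts, $\sum_kH_k\beta_k\geq\sum_k\rho_k\beta_k$.

The quantity $I_W(X)+I_W(X')-I_W(X+X')=I_W(X')-I_{W+X}(X')$ does not decrease when an independent summand is added to $X$ or to $X'$. Let $D,D'\subseteq\cN$ be disjoint, and add $U_D$ to $Z_D$ and $U_{D^c}$ to $Z_{D'}$. By \eqref{eabs}, each term coming from a $Z_u$ can then be removed at a cost of $O(1)$. Hence
\[
I_W(Z_D)+I_W(Z_{D'})\leq I_W(Z_{D\cup D'})+\kappa_z+O(n).
\]
Since $q=O(1)$ and $N\geq1/\eta$, it suffices to prove, for each residue class $D\subseteq\cN$ modulo $q$ and on average over these classes, the estimate
\begin{equation}\label{eclass}
\E I_W(Z_D)\geq\frac nq\sum_kH_k\beta_k-O(\eta n).
\end{equation}

Fix such a class $D$ and an offset $o\in D$ with $o<w$. Consider the \emph{windows} $[u,u+w)\subseteq\cN$ with $u\equiv o\pmod w$. Expand $H(W+Z_D)$ and $H(W)$ along the scales $s(z+u\alpha)$, and in each window discard the summands from outside it. This gives
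\begin{equation}\label{ewin}
\begin{split}
I_W(Z_D)\geq\sum_u\Big[&H\big(W+Z_{D\cap[u,u+w)};s(\gamma+w\alpha)\mid s(\gamma)\big)\\
&-H\big(W;s(\gamma+w\alpha)\mid s(\gamma)\big)-O(1)\Big]-O(1),
\end{split}
\end{equation}
where $\gamma=z+u\alpha$. Within a window, first refine the real scales one at a time, passing through $s(\gamma)+s^k$ with $s^k=\sum_{l\leq k}\ell_le_l$, and then refine all the remaining scales. The last refinement contributes at least $-O(1)$ to the bracket.

For the $k$th refinement, number the $w/q$ blocks of $D\cap[u,u+w)$ from $0$. Let $\zeta_i$ be the $k$th coordinate of the translation part of the $i$th of them. Let $\mathcal Z$ record the first $k-1$ coordinates of all of them, and put $V=\sum_ir_{\alpha,k}^{qi}\zeta_i$. The coordinates of $Z_{D\cap[u,u+w)}$ not recorded by $\mathcal Z$ form an $(s(\gamma)+s^{k-1})$-small vector. So the $k$th refinement contributes at least $\Psi_k(\gamma)-O(1)$ to the first term of the bracket, where
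\[
\Psi_k(\gamma)=H\big(W_k+r_{\gamma,k}V,\ \cD_{s_{k,\infty}(\gamma)+\ell_k}\ \big|\ \cD_{s(\gamma)+s^{k-1}}(W),\ \mathcal Z\big).
\]
Its contribution to the second term has average $\Delta_k(s^{k-1})=\Delta_k(0)+o(1)$.

Let $\sigma=H_k/(q\theta_k)$, which is at most $1$ by the choice of $q$. That choice also ensures that two sequences $(\zeta_i)$ which first differ at index $i$ give values of $V$ at least $2^{-qi\theta_k}/(2b_k)$ apart. By Kolmogorov's maximal inequality, outside an event of probability $O(N^2w^{-1/3})$, every initial segment $(\zeta_0,\dots,\zeta_{i-1})$ has conditional probability at most $2^{-iH_k+w^{2/3}}$ given $\mathcal Z$. Discard this event, and also the values of $\mathcal Z$ for which it has conditional probability above $1/2$. The remaining conditional laws of $V$ satisfy the hypothesis of Lemma~\ref{lproj} with $\ell=\ell_k$ and $\log K=w^{2/3}+O(N)$.

By part (2) of the Condition, the positive numbers $r_{\gamma_0,k}$, $\gamma_0\in\Z^m$, are dense in $(0,\infty)$. Choose a finite set $\Theta\subset\Z^m$ for which these numbers lie one in each interval of $\cD_{\ell_k}$ inside $[1,2)$. Choose $s^+$, with $s^+_{k,\infty}=0$, whose other coordinates exceed those of $s(\gamma_0)+s^{k-1}$ for all $\gamma_0\in\Theta$.

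In $\Psi_k(\gamma+\gamma_0)$ we may condition on $\cD_{s(\gamma)+s^+}(W)$ instead, and use the real scale $s_{k,\infty}(\gamma)+\ell_k$, losing only $O(1)$. Apply Lemma~\ref{lproj} with $X=W_k/r_{\gamma,k}$ and $y=r_{\gamma_0,k}$, where $\gamma_0$ is uniform on $\Theta$. For $w$ and $L$ large we obtain
\[
\E\Psi_k(\gamma)=\E\Psi_k(\gamma+\gamma_0)+o(1)\geq(1-\sigma)\Delta_k(s^+)+\sigma\ell_k-O(\eta w).
\]
By \eqref{edec},
\[
\E\Psi_k(\gamma)-\Delta_k(0)\geq\sigma\ell_k\beta_k-O(\eta w)=\frac wqH_k\beta_k-O(\eta w).
\]
Now average \eqref{ewin} over $z$, over the offset and over the class $D$. The starting points $u$ become uniform on $\{0,\dots,n-w\}$, and replacing this set by $\cN$ costs $O(wN)$. This gives \eqref{eclass} on average over the classes, and \eqref{elow} follows.

\emph{Step 3: an upper bound for complete digit sets.} We show that for each $k$,
\begin{equation}\label{eup}
\E\varphi_z(\cN\times\{k\})\leq n\beta_k\log b_k+O(\eta nN).
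\end{equation}
Fix $z$. Let $U^*=A_{z+n\alpha}U^{[d]}_{L\one-z}$ and $\psi(\cB)=I_{W+U^*}(U_{\cB})$. Since $H(U^*)=O(L)$, we have $\psi=\varphi_z+O(L)$.

Consider a window $[u,u+w)\subseteq\cN$ and put $\gamma=z+u\alpha$, $s'=s(\gamma+w\alpha)$ and $s''=s'-\ell_ke_k$. Call the last $w''=\lfloor\ell_k/\log b_k\rfloor$ positions of the window its \emph{tail}. Let $U''$ be the sum of the $k$th coordinate terms $A_{z+u'\alpha}U^k_{u'}$ over the tail, and let $U'$ be the same sum over the rest of the window. Put $V=U^*+U_{[u+w,n)}$ and $X=W+V$. We claim that
\begin{equation}\label{etail}
I_{X+U'}(U'')\leq\ell_k-H(W;s'\mid s'')+O(1).
\end{equation}

Let $Y$ have $k$th coordinate $r_{\gamma+w\alpha,k}\,j$, with $j$ uniform on $\{0,\dots,b_k^{w''}-1\}$, and let its other coordinates be zero. Reducing $U'+Y$ modulo $r_{\gamma,k}b_k^{w''-w}\Z$ determines $j$. Thus $U'+Y$ has entropy $w\log b_k$, and so does $U'+U''$, by \eqref{edigits}. Both lie in $r_{\gamma,k}(b_k^{-w}\Z\cap[-C,C])$, with $C=O(1)$. By \eqref{esame},
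\[
I_{X+U'}(U'')=I_{X+U'}(Y)+O(1)\leq I_X(Y)+O(1).
\]
The vector $V$ is $s'$-small, so $H(X)\geq H(W;s')+H(V)-O(1)$. By \eqref{edigits}, $2^{H(V)}=\prod_lb_l(\alpha'-\gamma-w\alpha)$. An atom of $\cD_{s'}$ therefore contains $O(2^{H(V)})$ points of $\Gamma_{\alpha'}$, and an atom of $\cD_{s''}$ contains $O(2^{H(V)+\ell_k})$. Since $X+Y\in\Gamma_{\alpha'}$ and $V+Y$ is $s''$-small,
\[
H(X+Y)\leq H(W;s'')+H(V)+\ell_k+O(1).
\]
This proves \eqref{etail}.

To add up these bounds we condition on a sparse random set, a device used in \cite{Mo}. Let $Q$ contain each $u\in\cN$ independently with probability $\eta$, and put $c_u=\E_Q\psi((u,k)\mid Q\setminus\{u\})$. Since $\E_Q\psi(Q)=O(\eta nN)$, subadditivity gives
\begin{equation}\label{ecu}
\sum_uc_u\geq\E_Q\psi(\cN\times\{k\}\mid Q)\geq\psi(\cN\times\{k\})-O(\eta nN).
\end{equation}
Take any order on $\cN$, and let $D_u$ be the set of predecessors of $u$. By submodularity,
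\[
c_u-\psi((u,k)\mid D_u)\leq\delta_u:=\E_Q\big[\psi(u\mid Q\setminus\{u\})-\psi(u\mid D_u\cup Q\setminus\{u\})\big],
\]
and $\delta_u\geq0$. By the definition of $\kappa_z$ and \eqref{egreedy},
\begin{align*}
\eta\sum_u\E_Q\psi(u\mid Q\setminus\{u\})\leq\E_Q\psi(Q)&\leq\E_Q\psi(Q\mid Q^c)+\kappa_z+O(L)\\
&\leq\eta\psi(\cN)+\kappa_z+O(L).
\end{align*}
On the other hand, $\sum_u\psi(u\mid D_u\cup Q)=\psi(\cN)-\psi(Q)$. For $n$ large we conclude that
\begin{equation}\label{edelta}
\sum_u\delta_u\leq\kappa_z/\eta+O(\eta nN).
\end{equation}

Given an offset modulo $w$, cut $\cN$ into windows and at most two shorter end pieces. Order $\cN$ so that later pieces come first, and increasingly within each piece. By the chain rule and submodularity, the sum of $\psi((u',k)\mid D_{u'})$ over the tail of a window is at most $I_{X+U'}(U'')$.

Sum \eqref{etail} over the windows, use \eqref{edelta}, and average over the offset and $z$. Apart from $O(w)$ positions at the ends, each position lies in a tail for a proportion $w''/w$ of the offsets. By \eqref{edec}, the average of $H(W;s'\mid s'')$ is $\Delta_k(0)+o(1)$. Using $\E\kappa_z\leq\eta^2nN$, we get
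\[
\frac{w''}w\,\E\sum_uc_u\leq\frac nw\,\ell_k\beta_k+O(\eta nN).
\]
Since $w''/w=\theta_k/\log b_k+O(1/w)$ is bounded below, this and \eqref{ecu} give \eqref{eup}.

Finally, $\cL_z(f)\leq\sum_kf_k\varphi_z(\cN\times\{k\})$ by subadditivity. So the lemma follows from \eqref{elow} and \eqref{eup}.
\end{proof}

\begin{proof}[Proof of Theorem~D]
Fix a small $\eta>0$. For a block $\omega$ of type $\alpha$ and length $N$, and an admissible $\rho$, put $\tilde f_k=\eta+(1-2\eta)\rho_k/\log b_k(\alpha)$ and
\[
\delta(\omega,\rho)=\frac1N\sup_W\Big[\int_0^1I_W\big(U_\alpha^{\{k:\,\tilde f_k>\lambda\}}\big)\,d\lambda-I_W(Z)\Big].
\]
Clearly $\delta(\omega,\rho)\leq O(1)$. Let $\omega'$ be the padded block of type $\alpha'=n\alpha+L\one$ constructed before Lemma~\ref{lgain}. By Lemma~\ref{ldecode} and conditioning on $z$, the vector $n\rho$ is admissible for $\omega'$. We claim that if $N\geq1/\eta$, and $L$ and then $n$ are large in terms of $N$ and $\eta$, then
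\begin{equation}\label{erec}
\delta(\omega',n\rho)\leq\max\{\delta(\omega,\rho)-\eta^4/4,\ C_3\eta\},
\end{equation}
where $C_3$ depends only on $\Phi$.

Let $W$ be given. By conditioning on its class modulo $\Gamma_{\alpha'}$ and translating, we may assume that $W\in\Gamma_{\alpha'}$. Conditioning on $z$ gives
\[
I_W(S_{\omega'}(0))\geq\E I_W(Z_{\cN}).
\]
By \eqref{esame}, $I_W(U^J_{\alpha'})=\varphi_z(\cN\times J)+O(L)$ for all $J$ and $z$. The vector $\tilde f$ of $(\omega',n\rho)$ is at most that of $(\omega,\rho)$. Hence the integral in the definition of $\delta(\omega',n\rho)$ is at most $\E\cL_z(\tilde f)+O(L)$.

Suppose first that $\E\kappa_z>\eta^2nN$. Replace the $n$ terms of $Z_{\cN}$ one at a time, using the definition of $\delta(\omega,\rho)$, and then apply Lemma~\ref{lgain} with $\tilde f$. This gives
\[
\E I_W(Z_{\cN})\geq\E\varphi_z(\cR)-\delta(\omega,\rho)nN\geq\E\cL_z(\tilde f)-\big(\delta(\omega,\rho)-\eta^4/2\big)nN.
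\]
If instead $\E\kappa_z\leq\eta^2nN$, then Lemma~\ref{lrigid} gives
\[
\E I_W(Z_{\cN})\geq\E\cL_z(\tilde f)-O(\eta nN),
\]
because $|\tilde f_k-f_k|\leq\eta$. This proves \eqref{erec}.

Now iterate the construction. One step makes the length at least $1/\eta$, and after $O(\eta^{-4})$ further steps we have $\delta\leq C_3\eta$. The parameters of each step depend only on $\eta$ and the current length, and not on the block or on $\rho$. Choose them so that each step adds at most a proportion $\eta^5$ of padding letters. The total proportion of padding is then $O(\eta)$. Returning from $\tilde f$ to $f$ costs $O(\eta)$ times the length. Taking $\eta$ to be a small multiple of $\eps$ proves the theorem.
\end{proof}

\section{Proof of Proposition C}\label{sC}

The parameters are now arbitrary real numbers. Fix $N$, and cut each infinite word $\ii$ into consecutive segments, the $l$th of which consists of $l$ words of length $N$. Let $\pp_{\ii}$ be the strategy which, on the time interval occupied by a segment, equals the empirical distribution of the words in that segment.

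Let $T$ be a large integer. Only $O(\sqrt T)$ segments meet $[0,C_0T]$, so their empirical distributions can be chosen in $2^{o(T)}$ ways. Fix one choice, and take $\tau_1,\dots,\tau_d\leq C_0T$ attaining the minimum in \eqref{ecut}. Move each $\tau_k$ forward to the end of a segment. This changes the expression by $o(T)$.

Consider the $l$th segment, with empirical distribution $P$, and let $J$ be the set of $k$ such that the segment ends by time $\tau_k$. By the usual bound for the number of sequences with given frequencies, there are at most $2^{lNh_J(P)}$ possibilities for the sequence of tuples $(S_{\mathbf j,k})_{k\in J}$, as $\mathbf j$ runs through the words of the segment.

These sequences, taken over all segments, confine the $k$th coordinate of the point coded by $\ii$ to an interval of length $O\big(2^{-\int_0^{\tau_k}\chi_k(\pp_{\ii}(u))du}\big)$. Covering these intervals at scale $2^{-T}$ accounts for the second term of \eqref{ecut}. Therefore, for every $s\geq0$, the set
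\[
\Lambda_T(s)=\{x\in\Lambda:x\text{ has a coding }\ii\text{ with }F_{\pp_{\ii}}(T)\leq sT\}
\]
can be covered by $2^{sT+o(T)}$ cubes of side $2^{-T}$.

By rescaling, $F_{\pp}(T)\leq d_N^BT$ for every strategy. So $\Lambda=\Lambda_T(d_N^B)$, and $\overline{\dim}_B\Lambda\leq d_N^B$. Finally, let $s>d_N^H$. Since $F_{\pp}$ is $d$-Lipschitz, every point of $\Lambda$ lies in $\Lambda_T(s)$ for infinitely many integers $T$. Summing the covers over $T$ gives $\dim_H\Lambda\leq s$.\qed

\end{document}
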